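\documentclass[12pt,a4paper]{article}

\usepackage{latexsym}
\usepackage{amsfonts,amsmath}

\title{Sharp stability of the Busemann-Straus-Grinberg inequality
and of the $k$-plane transform inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\proof}{{\it Proof: }}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\theend}{\mbox{}\hfill\raisebox{-1ex}{Q.E.D.}\\}

\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\begin{document}

\maketitle

\begin{abstract}
We determine the deficit in the affine isoperimetric inequality for
$k$-dimensional central sections in $\R^n$, up to a factor that depends only on
an upper bound for $n/k$. This yields a dimension-free stability version of the
Busemann intersection inequality. It also yields stability, with the optimal
exponent, of the endpoint inequality for the $k$-plane transform, for planes of
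every dimension and without any symmetry assumption.
\end{abstract}

The Busemann intersection inequality \cite{Bus53}, together with its extension
to sections of any dimension by H. Busemann, E.G. Straus \cite{BuS60} and
E.L. Grinberg \cite{Gri91} (Theorem~\ref{BSG}), is the basic affine
isoperimetric inequality for sections. Its analytic form is the endpoint estimate
for the Radon, X-ray and $k$-plane transforms, which goes back to D.M. Oberlin,
E.M. Stein \cite{ObS82}, S.W. Drury \cite{Dru84} and M. Christ \cite{Chr84}.
A. Baernstein, M. Loss \cite{BaL97} conjectured the best constant in this
estimate. The constant and the extremal functions were found by M. Christ
\cite{Chr11} for hyperplanes, and by A. Drouot \cite{Dro14} and T.C. Flock
\cite{Flo16} in general.

Much less is known about the sets and functions that are almost extremal.
For hyperplanes, M. Christ \cite{Chr11} proved that extremizing sequences are
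precompact up to symmetries. A. Drouot \cite{Dro15} obtained a stability version
in two cases: for hyperplanes, and for radial functions. The remaining case, that
of arbitrary functions and planes of codimension at least two, has to our knowledge
been open even for the X-ray transform in $\R^3$. The usual route to stability,
due to G. Bianchi, H. Egnell \cite{BiE91}, needs a compactness theorem, and it
gives no control on the constants. In this paper we settle the remaining case by
Steiner symmetrization. For hyperplanes, we show moreover that the constant in the
geometric estimate does not depend on the dimension.

The origin of $\R^n$ is denoted by $o$, the Euclidean norm by $\|\cdot\|$, and
the unit ball by $B^n$. We use $V$ for volume, $\mathcal{H}^k$ for
$k$-dimensional Hausdorff measure and $\Delta$ for symmetric difference, and
we set $\kappa_n=V(B^n)$. The norm whose unit ball is an $o$-symmetric ellipsoid
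$E$ is $\|\cdot\|_E$. Spheres and the Grassmannian $G(n,k)$ of linear
$k$-subspaces always carry their invariant probability measures. Let
$\mathcal{B}^n$ be the family of Borel sets in $\R^n$ of finite positive volume.
We assume throughout that $2\leq k\leq n-1$, and for $K\in\mathcal{B}^n$ we put
$$
\Phi_k(K)=\frac{\kappa_n^k}{\kappa_k^n\,V(K)^k}
\int_{G(n,k)}\mathcal{H}^k(K\cap L)^n\,dL .
$$
The following form of the inequality is proved in R.J. Gardner \cite{Gar07} for
bounded sets, and it extends to $\mathcal{B}^n$ by monotone convergence.

\begin{theo}[Busemann, Straus, Grinberg]
\label{BSG}
The functional $\Phi_k$ is ${\rm GL}(n)$ invariant, and $\Phi_k(K)\leq 1$ for
$K\in\mathcal{B}^n$. Equality holds for $o$-symmetric ellipsoids.
\end{theo}

To compare $K$ with ellipsoids, we use the quantity
$$
\Psi_k(K)=\max_E\left(\frac{k}{nV(K)}\int_K\|x\|_E^{k-n}\,dx\right)^n,
$$
where $E$ runs through the $o$-symmetric ellipsoids with $V(E)=V(K)$. For star
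bodies, the expression in parentheses is a normalized dual mixed volume. We have
$\Psi_k(K)\leq 1$, and $1-\Psi_k(K)^{1/n}$ is a weighted volume of $K\Delta E$
for the best $E$ (see (\ref{weighted})). Our main result says that the deficit
in Theorem~\ref{BSG} is equivalent to this distance.

\begin{theo}
\label{main}
For every $p_0>1$ there exists $\gamma>0$, depending only on $p_0$, such that if
$n/k\leq p_0$ and $K\in\mathcal{B}^n$, then
$$
\gamma\,(1-\Psi_k(K))\leq 1-\Phi_k(K)\leq 1-\Psi_k(K).
$$
\end{theo}

We have not tried to optimize the dependence of $\gamma$ on $p_0$.
Let us express Theorem~\ref{main} in terms of more familiar distances.
Let $\alpha(K)$ be the infimum of $V(K\Delta E)/V(K)$ over the same ellipsoids
as above. The intersection body $IK$ is the star-shaped set with radial function
$u\mapsto\mathcal{H}^{n-1}(K\cap u^\bot)$.

\begin{coro}
\label{volume}
If $n/k\leq p_0$ and $K\in\mathcal{B}^n$, then
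$$
\Phi_k(K)\leq 1-\gamma\cdot\min\{1,(n-k)\,\alpha(K)^2\},
$$
where $\gamma>0$ depends only on $p_0$. In particular, there is an absolute
constant $\gamma_0>0$ such that for all $n\geq 3$,
$$
V(IK)\leq\left(1-\gamma_0\,\alpha(K)^2\right)
\frac{\kappa_{n-1}^n}{\kappa_n^{n-2}}\,V(K)^{n-1}.
$$
\end{coro}

For a convex body $K$, let $\delta_{\rm EL}(K)$ be the infimum of the
$\lambda\in[0,1]$ such that $E\subset K\subset e^\lambda E$ for some
$o$-symmetric ellipsoid $E$, and let $\delta_{\rm EL}(K)=1$ if there is no such
$\lambda$.

\begin{coro}
\label{convex}
If $K$ is a convex body in $\R^n$, then
$$
\Phi_k(K)\leq 1-\gamma\cdot\delta_{\rm EL}(K)^{\frac{n+3}2},
$$
where $\gamma>0$ depends only on $n$.
\end{coro}

\noindent{\bf Example } The exponent in Corollary~\ref{convex} cannot be lowered.
Let $K$ be the convex hull of $B^n$ and $\pm(1+\varepsilon)v$, where
$v\in S^{n-1}$ and $\varepsilon>0$ is small. The parallelogram law, applied to $v$
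and a unit vector in $v^\bot$, shows that $\delta_{\rm EL}(K)\geq\varepsilon/3$.
We have $V(K)=(1+s)\kappa_n$ with $s=O(\varepsilon^{\frac{n+1}2})$. Taking a ball
as $E$, we obtain
$$
\Psi_k(K)^{1/n}\geq
\frac{1+\frac kn\,s(1-n\varepsilon)}{(1+s)^{k/n}}\geq 1-k\varepsilon s,
$$
and hence $1-\Phi_k(K)=O(\varepsilon^{\frac{n+3}2})$.\\

We turn to the analytic form. For $1\leq j\leq d-1$, a function $F$ on $\R^d$
and an affine $j$-plane $H$, let $T_jF(H)$ be the integral of $F$ over $H$.
We equip the space of $j$-planes with a motion invariant measure, and we write
$C_{d,j}$ for the norm of $T_j$ from $L_p$ to $L_{d+1}$, where
$p=\frac{d+1}{j+1}$. By \cite{Chr11,Dro14,Flo16}, the norm is attained exactly
at the non-zero members of the family $\mathcal{E}$ of the functions
$$
c\,(1+\|\phi(y)\|^2)^{-\frac{j+1}2},
$$
where $c\in\mathbb{C}$, and $\phi$ is an invertible affine map of $\R^d$.

\begin{theo}
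\label{plane}
Let $1\leq j\leq d-1$ and $p=\frac{d+1}{j+1}$. Every complex valued
$F\in L_p(\R^d)$ with $\|F\|_p=1$ satisfies
$$
\|T_jF\|_{d+1}\leq C_{d,j}
\left(1-\gamma\cdot\inf_{G\in\mathcal{E}}\|F-G\|_p^{\max\{p,2\}}\right),
$$
where $\gamma>0$ depends only on $d$. The exponent $\max\{p,2\}$ cannot be
lowered, and neither can the exponent $2$ in Corollary~\ref{volume}.
\end{theo}

In particular, for every $j$, any extremizing sequence is precompact up to the
symmetries of the problem.

The proof of Theorem~\ref{main} rests on the class reduction that
K.J. B\"or\"oczky \cite[Section~5]{Bor13} used for the Orlicz-Petty projection
inequality (see also \cite{Bor10}). One follows a sequence of symmetrizations that
tends to a ball, and then turns the direction of the last symmetrization used, so as
to stop at a prescribed distance from the ellipsoids. We stop at a distance that does
not depend on $K$, and therefore nothing is lost in the exponent. This reduction,
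Theorem~\ref{reduction}, takes the place of compactness, and it is proved in
Section~\ref{secreduction}. Continuous symmetrization serves a similar purpose in
M. Christ \cite{Chr17} and in J. Dolbeault, M.J. Esteban, A. Figalli, R.L. Frank,
M. Loss \cite{DEFFL}, and the latter paper is our model for a dimension-free
statement.

What remains is an estimate in a neighbourhood of the ball whose size does not
shrink with the dimension. As in M. Christ \cite{Chr14} and in \cite{DEFFL}, we
split the perturbation according to its size. We then control the higher order terms
by applying Theorem~\ref{BSG} to large multiples of the pieces. This is impossible
for the negative piece, where we use a random flag and hypercontractive bounds, in
the manner of B. Klartag, O. Regev \cite{KlR11}.

\section{Some facts about sections and spherical harmonics}
\label{secfacts}

From now on, we set
$$
p=n/k,\qquad m=n-k,\qquad d=n-1,
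$$
and $r'$ denotes the exponent conjugate to $r$. Let $\sigma$ be the probability
measure on $S^{n-1}$. For a function $f$ on $S^{n-1}$, let $\bar f$ be its mean,
and let $Rf(L)$ be its mean over $L\cap S^{n-1}$ for $L\in G(n,k)$. Thus
$\int Rf=\bar f$.

To a Borel set $K$ of finite volume, we assign the even function
$$
f_K(u)=\frac k2\int_{\R}\one_K(tu)\,|t|^{k-1}\,dt .
$$
Among the subsets of $\R$ on which $|t|^{n-1}$ has a given integral, a symmetric
interval maximizes the integral of $|t|^{k-1}$. Hence polar coordinates give
\begin{equation}
\label{fK}
\mathcal{H}^k(K\cap L)=\kappa_k\,Rf_K(L)
\mbox{ \ and \ }\|f_K\|_p^p\leq V(K)/\kappa_n .
\end{equation}
If $K$ is $o$-symmetric and star-shaped, then $f_K$ is the $k$th power of its radial
function, and equality holds in (\ref{fK}). So Theorem~\ref{BSG} implies that
\begin{equation}
\label{Rbound}
\|Rf\|_n\leq\|f\|_p\mbox{ \ for $f\in L_p(S^{n-1})$}.
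\end{equation}

If $V(K)=\kappa_n$, then
\begin{equation}
\label{PhiPsi}
\Phi_k(K)^{1/n}=\|Rf_K\|_n\mbox{ \ and \ }
\Psi_k(K)^{1/n}=\max_{A\in{\rm SL}(n)}\int f_K(u)\,\|Au\|^{-m}\,d\sigma(u).
\end{equation}
The function $\|Au\|^{-m}$ has norm one in $L_{p'}$. As $A$ tends to infinity, it
tends to zero in measure, and hence weakly in $L_{p'}$. Thus the maximum is indeed
attained. Since $|f_K-f_{K'}|\leq f_{K\Delta K'}$, it follows from
(\ref{fK})--(\ref{PhiPsi}) that $\Phi_k$ and $\Psi_k$ are continuous on the sets of
volume $\kappa_n$ with respect to the metric $V(K\Delta K')$.

We say that $K$ is in optimal position if $V(K)=\kappa_n$, and the maximum in
(\ref{PhiPsi}) is attained at the identity. Every $K\in\mathcal{B}^n$ has a linear
image in this position, and $\Psi_k$ is ${\rm GL}(n)$ invariant. Let $P_l$ be the
orthogonal projection onto the spherical harmonics of degree $l$. Differentiating at
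the identity, we see that in optimal position
\begin{equation}
\label{optimal}
\Psi_k(K)^{1/n}=\bar f_K\mbox{ \ and \ }P_2f_K=0.
\end{equation}
Since $K\backslash B^n$ and $B^n\backslash K$ have the same volume, we also have
\begin{equation}
\label{weighted}
1-\Psi_k(K)^{1/n}=\frac{k}{n\kappa_n}\int_{K\Delta B^n}
\left|\,\|x\|^{-m}-1\right|\,dx .
\end{equation}

Next we recall that $\|Rh\|_2^2=\sum_{j\geq 0}\lambda_j\|P_{2j}h\|_2^2$, where
\begin{equation}
\label{eigen}
\lambda_0=1\mbox{ \ and \ }
\frac{\lambda_{j+1}}{\lambda_j}=\frac{(2j+1)(2j+m)}{(2j+k)(2j+d)}.
\end{equation}
Indeed, by the Funk-Hecke formula, $\lambda_j$ is the mean of the Gegenbauer
polynomial ${}_2F_1(-j,j+\frac n2-1;\frac d2;1-t^2)$, where $t$ is a coordinate
function on $S^{k-1}$. This mean is
${}_3F_2(-j,j+\frac n2-1,\frac{k-1}2;\frac d2,\frac k2;1)$, and the
Pfaff-Saalsch\"utz formula gives (\ref{eigen}). As $k\geq 2$, we deduce that
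\begin{equation}
\label{gap}
\lambda_1=\frac{p-1}{n-1}<1\mbox{ \ and \ }
\lambda_j\leq\mbox{$\frac34$}\,\lambda_1\mbox{ \ for $j\geq 2$}.
\end{equation}

We need the sharp Hardy-Littlewood-Sobolev inequality of E.H. Lieb \cite{Lie83}, in
the form given by W. Beckner \cite{Bec93}. It states that if $2\leq r<\infty$ and
$a=d/r$, then
\begin{equation}
\label{HLS}
\sum_{l\geq 0}\frac{\|P_lh\|_2^2}{\beta_l}\leq\|h\|_{r'}^2,
\mbox{ \ where \ }\beta_l=\prod_{i=0}^{l-1}\frac{d-a+i}{a+i}.
\end{equation}
Since $\beta_2\leq r^2$, a special case is
\begin{equation}
\label{P2}
\|P_2h\|_2\leq r\,\|h\|_{r'}.
\end{equation}
Let $r_*=\frac{6d}{3m+1}$. Using $m\geq 1$, $n\geq 3$ and $k\geq 2$, we have
\begin{equation}
\label{rstar}
r_*\geq\frac{3d}{2m}\geq\frac{p}{p-1}\mbox{ \ and \ }
\frac1{r_*}=\frac12-\frac{3k-4}{6d}\leq\frac12-\frac1{6p}.
\end{equation}

\begin{lemma}
\label{smoothing}
If $2\leq r\leq r_*$, then $\|Rh-\bar h\|_2\leq r\sqrt{\lambda_1}\,\|h\|_{r'}$.
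\end{lemma}
\proof By (\ref{HLS}) and $\beta_2\leq r^2$, it is enough to show that
$\lambda_j\beta_{2j}$ does not increase with $j$. For $x=2j$, the ratio of
consecutive terms is
$$
\frac{(x+1)(x+m)}{(x+a)(x+a+1)}\cdot\frac{(x+d-a)(x+d-a+1)}{(x+k)(x+d)}.
$$
It is a decreasing function of $a$, and $a\geq\frac m2+\frac16$. If $m=1$, then
$k=d$, and both fractions are at most $1$ for $a=\frac23$. If $m\geq 2$, then for
$a=\frac m2$ the ratio equals $\frac{U}{U+\tau}\cdot\frac{W+\tau}{W}$, where
$$
U=(x+1)(x+m),\qquad W=(x+k)(x+d),\qquad \tau=m(m-2)/4 .
$$
This is at most $1$ because $U\leq W$ and $\tau\geq 0$.
\theend

\section{Functions close to a constant}
\label{seclocal}

We start with a bound for the lower tail of $Rh$.

\begin{lemma}
\label{lowertail}
There exist absolute constants $c_0,C_0>0$ such that if $0\leq h\leq 1$ and
$\bar h\leq c_0$, then
$$
\int_{G(n,k)}e^{-4n(Rh-\bar h)}\leq e^{C_0m\bar h}+C_0\bar h .
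$$
\end{lemma}
\proof Let $M_0=e^{-16}$, $C_1=2e^{16}$ and $c_0=M_0/4$.

First we consider a sphere $S^\nu$, $\nu\geq 2$, and the mean $R_0$ over its great
$(\nu-1)$-spheres. Let $v:S^\nu\to[0,1]$ have mean $M$, and let
$0<\theta\leq 8\nu$. The operator $v\mapsto R_0v-\bar v$ is self-adjoint, and here
$\lambda_1=\nu^{-2}$ and $r_*=3\nu/2$. So the dual of Lemma~\ref{smoothing} gives
$$
\|R_0v-M\|_q\leq\frac q\nu\,\|v\|_2\leq\frac q\nu\sqrt M
\mbox{ \ for $2\leq q\leq\nu$}.
$$
For $q>\nu$, we have $\|R_0v-M\|_q^q\leq M^{\nu/2}$ as $|R_0v-M|\leq 1$. If
$M\leq M_0$, then the exponential series yields
$$
\int e^{-\theta(R_0v-M)}\leq 1+\sum_{q=2}^{\nu}(8e\sqrt M)^q+e^{8\nu}M^{\nu/2}
\leq e^{C_1M}.
$$
If $M>M_0$, then we apply this estimate to the function $M_0v/M\leq v$. In both cases,
\begin{equation}
\label{onestep}
\int e^{-\theta R_0v}\leq e^{-(\theta-C_1)M}+\frac{M}{M_0}\,e^{-(\theta-C_1)M_0}.
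\end{equation}

If $m>2n/C_1$, then the lemma holds because the integrand is at most
$e^{4n\bar h}\leq e^{2C_1m\bar h}$. Let $m\leq 2n/C_1$, and hence $k\geq n/2$. We
take a random flag $\R^n=L_0\supset L_1\supset\ldots\supset L_m$, where $L_i$ is a
uniform hyperplane of $L_{i-1}$. Then $L_m$ is uniform in $G(n,k)$. Let $h_i$ be the
mean of $h$ over $L_i\cap S^{n-1}$, so that $\mathbb{E}h_i=\bar h$, and let
$\theta_i=4n-C_1(m-i)\in[2n,4n]$. We use (\ref{onestep}) in $L_{i-1}$, where
$\nu=n-i\geq n/2$, and obtain
$$
\mathbb{E}e^{-\theta_ih_i}\leq\mathbb{E}e^{-\theta_{i-1}h_{i-1}}
+\frac{\bar h}{M_0}\,e^{-2nM_0}.
$$
Adding these inequalities, and multiplying by $e^{4n\bar h}\leq e^{nM_0}$, gives
$$
\mathbb{E}e^{-4n(h_m-\bar h)}\leq e^{C_1m\bar h}+\frac{m\bar h}{M_0}\,e^{-nM_0}
\leq e^{C_1m\bar h}+\frac{\bar h}{M_0^2}.\mbox{ \ }
$$
\theend

The next statement is the local form of Theorem~\ref{main}. By (\ref{Rbound}),
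$\int(Rf)^n$ is at most $(1+D/k)^k=1+D+O(D^2)$, and the point is the factor $\frac78$.

\begin{prop}
\label{local}
For every $p_0>1$ there exists $D_0>0$ with the following property. Let $p\leq p_0$,
and let $f\geq 0$ satisfy $\bar f=1$ and $P_2f=0$. If $D=k(\|f\|_p^p-1)\leq D_0$, then
$$
\int_{G(n,k)}(Rf)^n\leq 1+\mbox{$\frac78$}\,D .
$$
\end{prop}
\proof We may assume that $0<D\leq 1$. Let $\varepsilon,\eta\in(0,\frac1{12})$ be
parameters. Constants denoted by $C$ depend only on $p_0$ and on their subscripts.
The symbol $o(\cdot)$ refers to $D\to 0$ for fixed $p_0,\varepsilon,\eta$, and it is
uniform in $n$, $k$ and $f$. We set $g=f-1$, $N=n(p-1)\geq m\geq 1$ and
$\beta=\max\{p,2\}$, and we define
\begin{align*}
\varphi(t)&=k\left((1+t)^p-1-pt\right)=N\int_0^t(t-s)(1+s)^{p-2}\,ds
&&\mbox{for $t\geq-1$},\\
\psi(x)&=(1+x/n)^n-1-x&&\mbox{for $x\geq-n$}.
\end{align*}
Both functions are convex and non-negative, and they vanish at $0$. For a function $v$
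on $S^{n-1}$, let $X_v=n(Rv-\bar v)$. Then $D=\int\varphi(g)$, and our aim is to show
that $\int\psi(X_g)\leq\frac78D$.

The integral formula for $\varphi$ shows that
\begin{equation}
\label{phi}
\begin{array}{ll}
\varphi(t)\geq\frac12(1-\eta)^{p_0}Nt^2&\mbox{for $|t|\leq\eta$},\\
\varphi(t)\leq CNt^2&\mbox{for $|t|\leq\frac12$},\\
\varphi(t)\geq N((1+t)\ln(1+t)-t)&\mbox{for $t\geq 0$},\\
\varphi(\Lambda t)\leq\Lambda^\beta\varphi(t)&\mbox{for $t\geq 0$ and $\Lambda\geq 1$}.
\end{array}
\end{equation}
We divide $\{|g|>\eta\}$ into the set $\Omega_0$ where $f\leq e$, and the sets
$\Omega_l$, $l\geq 1$, where $e^l<f\leq e^{l+1}$. If $D_l$ is the integral of
$\varphi(g)$ over $\Omega_l$, then (\ref{phi}) yields
\begin{equation}
\label{layers}
N(l+1)e^l\sigma(\Omega_l)\leq C_\eta D_l .
\end{equation}
We split $g$ in two ways. First, $g=b+h_+-h_-$, where
$$
b=g\one_{\{|g|\leq\eta\}},\qquad h_+=g\one_{\{g>\eta\}},\qquad
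h_-=-g\one_{\{g<-\eta\}}.
$$
By (\ref{phi}) and (\ref{layers}),
\begin{equation}
\label{sizes}
N\|b\|_2^2\leq 2(1-\eta)^{-p_0}D\mbox{ \ and \ }N\bar h_\pm\leq C_\eta D .
\end{equation}
Secondly, $g=b+h+w$, where $w=h_+\one_{\{f^{p-1}>2p\}}$ and $h=h_+-w-h_-$. Where
$f^{p-1}>2p$, we have $\varphi(g)\geq k(f^p-pf)\geq nf$. Therefore
\begin{equation}
\label{wsize}
n\bar w\leq D .
\end{equation}

\noindent{\bf Step 1 } We claim that
\begin{equation}
\label{negligible}
\|X_h\|_2+\|X_{h_-}\|_2+\sqrt N\,\|P_2b\|_2=o(\sqrt D).
\end{equation}
Let $r_0\in(2,3)$ be given by $\frac1{r_0}=\frac12-\frac1{6p_0}$. Then
$r_0\leq r_*$ by (\ref{rstar}). We put $a_l=D_l+De^{-l}$, so that $\sum a_l\leq 3D$.
Suppose that $|v|\leq|g|\one_{\Omega_l}$, $r_0\leq r\leq l+3$ and $l\leq Cr$. Using
$|v|\leq e^{l+1}$, $\sqrt N\leq N^{1/r'}$ and (\ref{layers}), we have
\begin{align}
\nonumber
r\sqrt N\,\|v\|_{r'}&\leq C(l+1)e^l\,(N\sigma(\Omega_l))^{1-\frac1r}
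\leq C_\eta\left((l+1)e^l\right)^{\frac1r}a_l^{1-\frac1r}\\
\label{onelayer}
&\leq C_\eta\,a_l\left(\frac{(l+1)e^{2l}}{D}\right)^{\frac1r}
\leq C_\eta\,a_l\,D^{-\frac1{r_0}}.
\end{align}
The sum of these bounds over $l$ is at most $C_\eta D^{1-1/r_0}=o(\sqrt D)$.

For $v=h\one_{\Omega_l}$, we choose $r=\min\{r_*,l+3\}$. If $v\neq 0$ and $l\geq 1$,
then $l(p-1)<\ln(2p)$, and hence $l\leq Cr$ by (\ref{rstar}). Lemma~\ref{smoothing}
and (\ref{gap}) give $\|X_v\|_2\leq 2r\sqrt N\|v\|_{r'}$, so (\ref{onelayer}) settles
$X_h$. It also settles $X_{h_-}$, as $h_-$ vanishes outside $\Omega_0$. Finally,
$P_2b=-\sum_lP_2(g\one_{\Omega_l})$, and for these terms we use (\ref{P2}) and
(\ref{onelayer}) with $r=l+3$.\\

\noindent{\bf Step 2 } We claim that
\begin{equation}
\label{tail}
\int_{\{X_g\geq 3\varepsilon\}}\psi(X_g)\leq C_\varepsilon\eta D+o(D).
\end{equation}
If $X_g\geq 3\varepsilon$, then the largest $Y$ of the three values $X_b$, $X_{h_+}$,
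$-X_{h_-}$ satisfies $Y\geq\varepsilon$ and $\psi(X_g)\leq\psi(3Y)$. So it suffices to
bound the integral of $\psi(3Y)$ over $\{Y\geq\varepsilon\}$ for each of the three
functions.

We have $\psi(x)=\sum_{j=2}^nc_jx^j$, where $c_j={n\choose j}n^{-j}\in[j^{-j},1]$.
Let $j_0=\lceil\beta\rceil+1$. Then $j_0\leq C$, and $j_0\leq n$ because $p\leq n/2$
and $n\geq 3$. For $x\geq\varepsilon$, the terms of degree less than $j_0$ are at most
$C_\varepsilon x^{j_0}$. It follows that
\begin{equation}
\label{growth}
\psi(3x)\leq C_\varepsilon\Lambda^{-\beta-1}\psi(\Lambda x)
\mbox{ \ for $x\geq\varepsilon$ and $\Lambda\geq 3$}.
\end{equation}

Either let $v=b$ and $\Lambda=\frac1{4\eta}$, or let $v=h_+$ and let $\Lambda\geq 3$
be any fixed number. If $D$ is small enough, then
$$
\Lambda(v-\bar v)\geq-\mbox{$\frac12$}\mbox{ \ and \ }
D'=\int\varphi(\Lambda(v-\bar v))\leq C\Lambda^\beta D .
$$
For $v=b$, this follows from $|\Lambda(b-\bar b)|\leq\frac12$, (\ref{phi}) and
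(\ref{sizes}). For $v=h_+$, the integrand is at most
$\varphi(\Lambda h_+)+\varphi(-\Lambda\bar h_+)$, and hence
$D'\leq\Lambda^\beta D+C_\eta\Lambda^2D^2$. We apply (\ref{Rbound}) to the positive
function $1+\Lambda(v-\bar v)$. For small $D$, it yields
$$
\int\psi(\Lambda X_v)\leq(1+D'/k)^k-1\leq C\Lambda^\beta D .
$$
Therefore (\ref{growth}) gives
$$
\int_{\{X_v\geq\varepsilon\}}\psi(3X_v)\leq C_\varepsilon D/\Lambda .
$$
This is $4C_\varepsilon\eta D$ for $v=b$. For $v=h_+$, the integral is $o(D)$ since
$\Lambda$ is arbitrary.

Now let $Y=-X_{h_-}$. We have $0\leq h_-\leq 1$ and $m\bar h_-\leq C_\eta D$. As $Y$
has mean zero, Lemma~\ref{lowertail} shows that $\int(e^{4Y}-1-4Y)\leq C_\eta D$ for
small $D$. For any $M\geq 1$ and $y\geq 0$,
$$
\psi(3y)\leq e^{3y}-1-3y\leq C_M\,y^2+Ce^{-M}(e^{4y}-1-4y).
$$
By (\ref{negligible}), the integral of $\psi(3Y)$ over $\{Y\geq\varepsilon\}$ is at
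most $o(D)+C_\eta e^{-M}D$. Since $M$ is arbitrary, it is $o(D)$, and (\ref{tail})
follows.\\

\noindent{\bf Step 3 } It remains to consider the set $\{X_g<3\varepsilon\}$. There
$$
\psi(X_g)\leq e^{3\varepsilon}\,\frac{n-1}{2n}\,X_g^2,
$$
because $\psi''(x)=\frac{n-1}n(1+x/n)^{n-2}$. Let $Z=\min\{X_w,3\varepsilon\}$. On
this set we have
$$
|X_g|\leq|X_b+X_h|+|Z|.
$$
This is clear if $X_w\leq 3\varepsilon$, and otherwise $X_b+X_h<X_g<3\varepsilon=Z$.
According to (\ref{wsize}), $X_w\geq-D$ and $\|X_w\|_1\leq 2D$. Thus
$\|Z\|_2^2\leq 6\varepsilon D$ if $D\leq 3\varepsilon$. In addition, (\ref{gap}),
(\ref{sizes}) and (\ref{negligible}) yield
$$
\frac{n-1}{2n}\,\|X_b\|_2^2\leq\frac N2\left(\|P_2b\|_2^2+\mbox{$\frac34$}\|b\|_2^2\right)
\leq\mbox{$\frac34$}(1-\eta)^{-p_0}D+o(D).
$$
Combining these estimates with (\ref{negligible}) and (\ref{tail}), we arrive at
$$
\frac1D\int\psi(X_g)\leq e^{3\varepsilon}
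\left(\sqrt{\mbox{$\frac34$}(1-\eta)^{-p_0}}+\sqrt{3\varepsilon}\right)^2
+C_\varepsilon\eta+o(1).
$$
The right hand side is less than $\frac78$ if we choose first $\varepsilon$, then
$\eta$, and then $D_0$ small enough.
\theend

\section{Proof of Theorem~\ref{main} and its corollaries}
\label{secmain}

Sets that are far from the ellipsoids are handled by the following statement, whose
proof we postpone to Section~\ref{secreduction}.

\begin{theo}
\label{reduction}
Let $s\in(0,1)$ and $\varepsilon>0$. If $K\in\mathcal{B}^n$ and $\Psi_k(K)<s$, then
there exists $K'\in\mathcal{B}^n$ with $\Psi_k(K')=s$ and
$\Phi_k(K')>\Phi_k(K)-\varepsilon$.
\end{theo}

\noindent{\it Proof of Theorem~\ref{main}: } We may assume that $K$ is in optimal
position, and we abbreviate $\Phi=\Phi_k(K)$ and $\Psi=\Psi_k(K)$. Jensen's inequality
and (\ref{optimal}) give $\Phi\geq\bar f_K^{\,n}=\Psi$, which is the upper bound on the
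deficit.

For the lower bound, let $s=(1+D_0)^{-1}$, where $D_0$ comes from
Proposition~\ref{local}. Assume first that $\Psi\geq s$. By (\ref{fK}) and
(\ref{optimal}), the function $f=f_K/\bar f_K$ satisfies $\bar f=1$, $P_2f=0$ and
$$
D=k(\|f\|_p^p-1)\leq k(\Psi^{-1/k}-1)\leq\Psi^{-1}-1\leq D_0 .
$$
Hence Proposition~\ref{local} yields
\begin{equation}
\label{near}
\Phi=\Psi\int(Rf)^n\leq\Psi+\mbox{$\frac78$}(1-\Psi)=1-\mbox{$\frac18$}(1-\Psi).
\end{equation}
If $\Psi<s$, then we apply (\ref{near}) to the set $K'$ of Theorem~\ref{reduction}, and
let $\varepsilon$ tend to zero. This gives $\Phi\leq 1-\frac18(1-s)$. Therefore we may
take $\gamma=\frac18(1-s)$.
\theend

\noindent{\it Proof of Corollary~\ref{volume}: } Let $K$ be in optimal position, and let
$t=V(K\backslash B^n)/\kappa_n$, so that $\alpha(K)/2\leq t\leq 1$. For given $t$, the
integral of $\|x\|^{-m}$ over $K$ is largest if $K\cap B^n$ and $K\cup B^n$ are balls
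centred at $o$. It follows that
$$
\Psi_k(K)^{1/n}\leq(1-t)^{k/n}+(1+t)^{k/n}-1\leq 1-\frac{km}{n^2}\,t^2 .
$$
Thus $\Psi_k(K)\leq\exp(-m\,\alpha(K)^2/(4p_0))$, and Theorem~\ref{main} gives the first
estimate. The second one is the case $k=n-1$, where we may take $p_0=\frac32$, and use
$\alpha(K)\leq 2$.
\theend

\noindent{\it Proof of Corollary~\ref{convex}: } Let $K$ be in optimal position, and let
$t=\delta_{\rm EL}(K)/10>0$. If $(1-t)B^n\not\subset K$, then the interior of $K$ misses
a cap of depth $t/2$ of the ball $(1-\frac t2)B^n$.

If $(1-t)B^n\subset K$, then $K\not\subset(1+5t)B^n$ because
$\ln\frac{1+5t}{1-t}<10t$. So $(1+5t)v\in K$ for some $v\in S^{n-1}$, and $K$ contains
the ball $\frac{1+5t}2\,v+\frac{1-t}2\,B^n$. The half space $x\cdot v\geq 1+t$ cuts a cap
of depth $t$ from this ball.

In both cases, $K\Delta B^n$ contains a set of volume at least $c\,t^{\frac{n+1}2}$ whose
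distance from $S^{n-1}$ is at least $t/2$, where $c>0$ depends on $n$. The corollary now
follows from (\ref{weighted}), $1-\Psi_k\geq 1-\Psi_k^{1/n}$ and Theorem~\ref{main}.
\theend

\section{Proof of Theorem~\ref{plane}}
\label{secplane}

Let $n=d+1$, $k=j+1$ and $\beta=\max\{p,2\}$. In this section, $c$ and $C$ are positive
constants that depend only on $n$.

We pass to the sphere by central projection (see \cite[Section~3]{Flo16}). Let $f$ be the
even function on $\R^n$ that is homogeneous of degree $-k$ and satisfies $f(y,1)=F(y)$.
Then the norm of $f$ in $L_p(S^{n-1})$ is $c\|F\|_p$. If the $j$-plane $H$ is at distance
$s$ from the origin, and $L$ is spanned by $H\times\{1\}$, then
$$
Rf(L)=c\sqrt{1+s^2}\;T_jF(H)\mbox{ \ and \ }dL=c\,(1+s^2)^{-n/2}\,dH .
$$
Thus $\|Rf\|_n=c\|T_jF\|_n$. The family $\mathcal{E}$ corresponds to the family
$\mathcal{E}'$ of complex multiples of the functions $\|Au\|^{-k}$, $A\in{\rm SL}(n)$.
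The map $f\mapsto f\circ A$ preserves $\mathcal{E}'$, $\|f\|_p$ and $\|Rf\|_n$, the last
one by the change of variables formula of H. Furstenberg, I. Tzkoni \cite{FuT71}. It is
therefore enough to show that if $\|f\|_p=1$ and $\delta=1-\|Rf\|_n$, then, after such a
map, $\|f-z\|_p^\beta\leq C\delta$ for some constant $z\in\mathbb{C}$.

Let $K$ be the star-shaped set with radial function $|f|^{1/k}$. We may assume that it is
in optimal position. Since $\Phi_k(K)\geq(1-\delta)^n$, Theorem~\ref{main} and
(\ref{optimal}) give $\int|f|\geq 1-C\delta$. So $g=|f|-1$ satisfies
$$
\int\left((1+g)^p-1-pg\right)=p\left(1-\int|f|\right)\leq C\delta .
$$
The integrand is at least $c|g|^p$ if $p\geq 2$, and at least $c\min\{g^2,|g|^p\}$ if
$p\leq 2$. Considering the sets $\{|g|\leq 1\}$ and $\{g>1\}$ separately, we obtain
\begin{equation}
\label{modulus}
\|g\|_p^\beta\leq C\delta\mbox{ \ and \ }\sigma(\Omega)\leq C\delta,
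\mbox{ \ where $\Omega=\{|f|<\frac12\}$}.
\end{equation}

Next we write $f=|f|\omega$ and $Rf(L)=|Rf(L)|\omega_L$, where $\omega$ is even and
$|\omega|=|\omega_L|=1$. Then $R|f|-|Rf|=\frac12R(|f|\,|\omega-\omega_L|^2)$ at $L$, and
$$
\int(R|f|)^{n-1}(R|f|-|Rf|)\leq\int\left((R|f|)^n-|Rf|^n\right)\leq n\delta .
$$
Outside a set of subspaces of measure at most $2\sigma(\Omega)$, we have
$R\one_\Omega\leq\frac12$, and hence $R|f|\geq\frac14$. As $|f|\geq\frac12$ outside
$\Omega$ and $|\omega-\omega_L|\leq 2$, it follows from (\ref{modulus}) and (\ref{gap}) that
$$
C\delta\geq\int R(|\omega-\omega_L|^2)(L)\,dL\geq\|\omega\|_2^2-\|R\omega\|_2^2
\geq(1-\lambda_1)\|\omega-z\|_2^2,
$$
where $z=\int\omega$. Since $|\omega-z|\leq 2$, this implies
$\|\omega-z\|_p^\beta\leq C\delta$. The required estimate follows from (\ref{modulus}) and
$|f-z|\leq|g|+|\omega-z|$.

Finally, we check that the exponents are optimal. Near the constant $1$, the family
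$\mathcal{E}'$ is a finite dimensional smooth manifold, on which convergence in $L_p$ is
uniform convergence. Its tangent space at $1$ consists of the harmonics of degrees $0$ and
$2$. For $f\geq 0$, the deficit $1-\|Rf\|_n/\|f\|_p$ is at most $1-\bar f/\|f\|_p$.

If $f=1+tY$ for a fixed real harmonic $Y\neq 0$ of degree $4$ and small $t>0$, then the
deficit is $O(t^2)$. The distance of $f$ from $\mathcal{E}'$ is of order $t$, and so is
$\alpha(K)$ for the corresponding star body $K$. If $f=1+\one_\Omega$, where $\Omega$ is a
pair of small antipodal caps, then the deficit is $O(\sigma(\Omega))$, while the distance
from $\mathcal{E}'$ is of order $\sigma(\Omega)^{1/p}$.
\theend

\section{Class reduction by turning the direction of symmetrization}
\label{secreduction}

It remains to prove Theorem~\ref{reduction}. All sets in this section have volume
$\kappa_n$, and continuity refers to the metric $V(K\Delta K')$. For $u\in S^{n-1}$, the
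Steiner symmetral of $K$ is
$$
S_uK=\left\{y+tu:\;y\in u^\bot,\;|t|<\mbox{$\frac12$}\mathcal{H}^1(K\cap(y+\R u))\right\}.
$$
We have $V(S_uK\Delta S_uK')\leq V(K\Delta K')$, and $S_{Ou}K=OS_u(O^{-1}K)$ for every
rotation $O$. Therefore $S_uK$ is continuous in both $K$ and $u$. In addition, for every $K$
some sequence of successive Steiner symmetrals of $K$ tends to $B^n$ (see H.J. Brascamp,
E.H. Lieb, J.M. Luttinger \cite{BLL74}).

We call a set $u$-elementary if it is a finite union of sets $Q+Ju$, where the sets
$Q\subset u^\bot$ are bounded, Borel and pairwise disjoint, and each $J$ is a finite union of
disjoint non-degenerate compact intervals. Such sets are dense for every $u$. The next lemma
uses the sliding argument of C.A. Rogers \cite{Rog57} and of \cite{BLL74}.

\begin{lemma}
\label{sliding}
If $K$ is $u$-elementary, then there is a continuous path from $K$ to $S_uK$ along which
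$\Phi_k$ does not decrease. Moreover, $\Phi_k(S_uK)\geq\Phi_k(K)$ for every $K$.
\end{lemma}
\proof Almost every $L\in G(n,k)$ has the form $\{y+(a\cdot y)u:\,y\in M\}$ for a
$k$-subspace $M$ of $u^\bot$ and an $a\in M$. The squared length of the projection of $u$ to
$L$ is $\|a\|^2/(1+\|a\|^2)$, and it has the beta distribution with parameters $k/2$ and $m/2$.
By the invariance under the orthogonal maps fixing $u$, we obtain
$dL=c\,(1+\|a\|^2)^{-n/2}\,da\,dM$ for a constant $c>0$. On the other hand, the map
$y\mapsto y+(a\cdot y)u$ multiplies $\mathcal{H}^k$ by $(1+\|a\|^2)^{1/2}$. The two factors
cancel in the definition of $\Phi_k$, and hence $\Phi_k(K)$ is a constant multiple of
\begin{equation}
\label{graph}
\int\!\int_{M^n}\mathcal{H}^k\{a\in M:\,y_i+(a\cdot y_i)u\in K\mbox{ for $i=1,\ldots,n$}\}
\,dy_1\ldots dy_n\,dM .
\end{equation}

Let $K$ be $u$-elementary. We replace each of its intervals $[z-\varrho,z+\varrho]$ by
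$[\tau z-\varrho,\tau z+\varrho]$, and let $\tau$ decrease from $1$. As long as the intervals over
each $Q$ are disjoint, the integrand in (\ref{graph}) is a finite sum of terms of the form
$$
\mathcal{H}^k\{a\in M:\,|a\cdot y_i-\tau z_i|\leq\varrho_i\mbox{ for $i=1,\ldots,n$}\}.
$$
For almost all $(y_1,\ldots,y_n)$, the $y_i$ span $M$. Then such a term is the volume of the
bounded section at height $\tau$ of an $o$-symmetric convex set in $M\times\R$. By the
Brunn-Minkowski inequality, it does not decrease as $\tau\geq 0$ decreases.

When two intervals over the same $Q$ touch, we merge them and start the motion again. After
finitely many such steps there is one interval over each $Q$, and the last motion ends at
$\tau=0$ with $S_uK$, up to a null set. This proves the first statement. The second one follows
by density and continuity.
\theend

\noindent{\it Proof of Theorem~\ref{reduction}: } We fix $u_1\in S^{n-1}$. As $\Phi_k$ and
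$\Psi_k$ are continuous and invariant under dilation, it suffices to consider a
$u_1$-elementary $K$ of volume $\kappa_n$ with $\Psi_k(K)<s$, and to find $K'$ with
$\Psi_k(K')=s$ and $\Phi_k(K')\geq\Phi_k(K)$. Let $K_1=S_{u_1}K$.

If $\Psi_k(K_1)\geq s$, then $\Psi_k$ takes the value $s$ on the path of Lemma~\ref{sliding},
and we choose $K'$ on this path.

If $\Psi_k(K_1)<s$, then we take $u_2,u_3,\ldots$ such that the sets
$K_{i+1}=S_{u_{i+1}}K_i$ tend to $B^n$. Since $\Psi_k(B^n)=1$, there exists $i\geq 1$ with
$$
\Psi_k(K_i)<s\leq\Psi_k(K_{i+1}).
$$
The function $w\mapsto\Psi_k(S_wK_i)$ is continuous on the connected set $S^{n-1}$. Its value
at $u_i$ is $\Psi_k(K_i)$, because $K_i$ is already a Steiner symmetral in this direction, and
its value at $u_{i+1}$ is $\Psi_k(K_{i+1})$. Hence it equals $s$ at some $w$. The set
$K'=S_wK_i$ arises from $K$ by finitely many Steiner symmetrizations, so
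$\Phi_k(K')\geq\Phi_k(K)$ by Lemma~\ref{sliding}.
\theend

\end{document}
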